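\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bk}{\boldsymbol k}
\newcommand{\ba}{\boldsymbol a}
\newcommand{\bb}{\boldsymbol b}
\newcommand{\bc}{\boldsymbol c}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\e}{\mathbf e}
\newcommand{\out}{\operatorname{out}}

\begin{document}

\title[Optimal stability time for NLS in low regularity]{The optimal stability time for some nonlinear Schr\"odinger equations on $\T^d$ in low regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
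Bernier and Gr\'ebert showed that a bounded Fourier multiplier with logarithmic small divisors keeps the solutions of NLS on $\T^d$ of size $\eps$ in $H^s$, $s>d/2$, during a time $\exp(c|\log\eps|^2/\log|\log\eps|)$. We prove that this time is optimal. We consider the cubic equation in dimension $d\ge2$, with a random multiplier taking polylogarithmically many independent values on each dyadic block. Almost surely, all small solutions are stable up to that time, while for every small $\eps$ some solution has its $H^s$ norm multiplied by any prescribed factor before the time $\exp(C|\log\eps|^2/\log|\log\eps|)$. We also show that coarser multipliers do better. Dyadic ones give stability up to $\exp(c|\log\eps|^2)$, and lacunary ones give existence up to $\exp\exp(|\log\eps|^{1/2-o(1)})$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Birkhoff normal forms give lower bounds on the time during which small solutions of a non-resonant Hamiltonian PDE remain small. It is seldom known whether such a bound describes the equation or only the method. We answer this question for the low regularity theory of Bernier and Gr\'ebert \cite{BG}. The equation is
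\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu=-\Delta u+V*u+\sigma|u|^{2p}u,\qquad x\in\T^d,
\end{equation}
where $p\ge1$ is an integer and $\sigma=\pm1$. We write $u=\sum u_ke^{ik\cdot x}$, $\|u\|_{H^s}^2=\sum\langle k\rangle^{2s}|u_k|^2$ and $(V*u)_k=V_ku_k$. The linear frequencies are $\omega_k=|k|^2+V_k$.

Each partition of $\Z^d$ into finite \emph{cells} defines a random multiplier: $V_k=X_{\mathfrak c}$ if $k$ belongs to the cell $\mathfrak c$, where the $X_{\mathfrak c}$ are independent and uniform in $[0,1]$. The example of \cite{BG} is the partition into the dyadic blocks $B_0=\{|k|<2\}$ and $B_n=\{2^n\le|k|<2^{n+1}\}$, $n\ge1$.

\begin{definition}
A partition is \emph{logarithmic} if, for some $C$, each $B_n$ is a union of at most $C(1+n)^C$ cells, all of diameter at most $C2^n(1+n)^{-7}$.
\end{definition}

For instance, one may cut $B_n$ by a grid of cubes of side $2^n(1+n)^{-\beta}$, with $\beta\ge7$. Throughout the paper $L=|\log\eps|$. The main result is the following.

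\begin{theorem}\label{th-main}
Let $d\ge2$, $p=1$, $\sigma=\pm1$, and let $V$ be the random multiplier of a logarithmic partition. Almost surely, for every $s>d/2$ there are $c,C,C_s>0$ with the following properties.
\begin{enumerate}[i)]
\item If $\eps$ is small enough and $\|u(0)\|_{H^s}\le\eps$, the solution of \eqref{NLS} exists and satisfies
$$\|u(t)\|_{H^s}\le C_s\eps\qquad\text{for}\quad|t|\le\exp\Big(c\,\frac{L^2}{\log L}\Big).$$
\item For every $K>1$ and every small enough $\eps$, there is a trigonometric polynomial $u(0)$ with $\|u(0)\|_{H^s}\le\eps$ whose solution satisfies
$$\|u(t)\|_{H^s}\ge K\eps\qquad\text{for some}\quad0\le t\le\exp\Big(C\,\frac{L^2}{\log L}\Big).$$
\end{enumerate}
\end{theorem}

Part i) is essentially due to \cite{BG} and holds for all $d$ and $p$. Part ii) is new. It holds for all $s>1$, and $C$ is an absolute constant times $s$. Our second result shows that this time can be exceeded when the multiplier takes fewer values.

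\begin{theorem}\label{th-coarse}
Let $d,p\ge1$ and $\sigma=\pm1$. The following statements hold almost surely, for all small enough $\eps$ and all data with $\|u(0)\|_{H^s}\le\eps$.
\begin{enumerate}[i)]
\item If the cells are the dyadic blocks and $s>d/2$, the solution exists and satisfies $\|u(t)\|_{H^s}\lesssim_s\eps$ for $|t|\le\exp(cL^2)$, where $c=c(s,d)>0$.
\item If the cells are the shells delimited by the radii $\exp\exp(j/\log j)$, $j\ge3$, and $s>s'>d/2$, the solution exists in $H^s$ and satisfies
$$\|u(t)\|_{H^{s'}}\lesssim_{s,s'}\eps\qquad\text{for}\quad|t|\le\exp\exp\Big(c\sqrt{L/\log L}\Big),$$
where $c>0$ is an absolute constant.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not prove upper bounds matching Theorem \ref{th-coarse}. In particular the exact time for the dyadic example remains open. We do not prove instability when $d=1$ or $p\ge2$.
\end{remark}

\subsection{Context and further bibliographical comments}
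For typical potentials, Bambusi and Gr\'ebert \cite{BaG} obtained stability in $H^s$ during a time $\eps^{-r}$, provided that $s$ is large with respect to $r$. This restriction was removed in \cite{BG}, where the time $\exp(L^2/(4\log L))$ is reached for every $s>d/2$. The assumption there is that the relevant small divisors of order $2q$ are only logarithmically small. Lower bounds of the form $\gamma c_1^q(\log\max|k_j|)^{-c_2q}$ are enough, see \cite[Remark 3.3]{BG}. A union bound shows that the multipliers of Theorem \ref{th-main} almost surely satisfy such a bound. So under this assumption the time of \cite{BG} cannot be improved, not even by removing the factor $\log L$.

The scale $\exp(cL^2/\log L)$ first appeared for lattices, in the work of Benettin, Fr\"ohlich and Giorgilli \cite{BFG}. For analytic data it comes out of an analysis of Bourgain \cite[(2.14)]{Bou}, and it has since been regarded as the likely optimal time. See \cite{FG,BCGW} for lower bounds of this kind in analytic and Gevrey classes. In finite dimension, examples approaching the Nekhoroshev time were built by Marco and Sauzin \cite{MS} and by Lochak and Marco \cite{LM}. For PDEs, Yu and Li \cite{YL} recently obtained matching upper bounds in Gevrey and ultra-differentiable classes on the circle. Their examples are nonlocal Hamiltonians with specially constructed frequencies and nonlinearities, and the bounds hold along a sequence $\eps_n\to0$. In Theorem \ref{th-main} the nonlinearity is $\pm|u|^2u$, the multiplier is random, the norm is a fixed Sobolev norm, and all small $\eps$ are covered.

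Growth of Sobolev norms for the cubic equation on $\T^2$ goes back to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}, with time estimates in \cite{GK}. Guardia \cite{Gua} allowed decaying potentials, for which the four-wave resonances survive at high frequency. Here the four-wave resonances that could move energy between dyadic blocks are destroyed, and a resonance of unbounded order has to be used. The closest construction is that of Chen \cite{Chen}, who obtained infinite cascades for $V=0$ by coupling a binary tree of right triangles to harmonics of a one-dimensional solution with tuned actions. We use the same kind of configuration. The new points are the selection of harmonics of order $L/\log L$ in a random spectrum, a lower bound on their size, and the control of the other modes on the resulting time scale.

\subsection{Ideas of the proof}
Two high modes $a,b$, almost orthogonal, can feed a mode close to $a+b$ by interacting with a low frequency background, which we call the \emph{bath}. Repeating this along a binary tree multiplies the $H^s$ norm by a large factor. The multiplier detunes each interaction by a quantity of order one, and the bath has to make up for it.

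The actions of the bath are of size $\eta=\eps^{O(1)}$, so they can only correct a detuning of that size. We therefore choose about $r$ modes out of a pool of $r^4$. A second moment argument, as for random subset sums \cite{KKLO}, gives a combination of their frequencies that cancels the detuning up to $\eta=r^{-r}$. This leads to $r\approx L/\log L$. The chosen modes have only $e^{O(r)}$ combinations of order $O(r)$. Hence all the other divisors we meet exceed $e^{-O(r)}\gg\eta$, and a normal form of order $O(r)$ remains perturbative.

The coupling is a coefficient of order $O(r)$ of this normal form. It is a sum of very many terms, which might cancel. We place the bath in two narrow clusters, so that all the leading terms have the same sign. The coupling is then $\exp(-O(r^2\log r))$, which is the inverse of the time in Theorem \ref{th-main}.

\medskip
\noindent{\bf Notation.} We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$. We denote by $\e_k$ the canonical basis of the integer sequences with finite support, and we set $n\cdot\omega=\sum n_k\omega_k$. The plane is identified with $\mathbb C$, and a dot denotes its real scalar product.

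\section{Polynomial formalism and normal form}\label{sec:NF}

\subsection{Functional setting}
Solutions depending on two variables are solutions on $\T^d$ with the same norms, and the trace on $\Z^2$ of a logarithmic partition is logarithmic. So in Sections \ref{sec:NF} and \ref{sec:proof} we take $d=2$, $p=1$ and $s>1$. Multiplying $u$ by $\exp(2i\sigma t\sum|u_k|^2)$, we obtain the equation
\begin{equation}\label{eq:wick}
i\dot u_k=\omega_ku_k+\sigma\!\!\sum_{k_1-k_2+k_3=k}\!\!\chi(k_1,k_2,k_3)\,u_{k_1}\overline{u_{k_2}}u_{k_3},\qquad\chi=1-\mathbf 1_{k_1=k_2}-\mathbf 1_{k_3=k_2}.
\end{equation}
Let $\|\cdot\|$ be a multiple of the $H^s$ norm that dominates the $\ell^1$ norm and is submultiplicative for the convolution of sequences.

\subsection{A class of polynomials}
A \emph{word} is a sequence $\bk=(k_1,\dots,k_q)$ of modes, its \emph{letters}, of odd length $|\bk|=q$. Its monomial, harmonic, output and divisor are
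\begin{gather*}
z^{\bk}=z_{k_1}\overline{z_{k_2}}\cdots z_{k_q},\qquad n(\bk)=\e_{k_1}-\e_{k_2}+\dots+\e_{k_q},\\
\out\bk=k_1-k_2+\dots+k_q,\qquad\Delta(\bk)=\big(n(\bk)-\e_{\out\bk}\big)\cdot\omega.
\end{gather*}
We call $\bk$ an \emph{action word} if $n(\bk)=\e_{\out\bk}$. A family of real coefficients $F_{\bk}$ defines the map $F(z)_k=\sum_{\out\bk=k}F_{\bk}z^{\bk}$. Its part of degree $q$ has norm at most $\sup|F_{\bk}|\,\|z\|^q$, and the same holds in $\ell^1$.

\subsection{Normal form}
We use a Poincar\'e--Dulac normal form, because we shall need to follow individual coefficients. Fix $\gamma\in(0,1)$ and an odd integer $R\ge3$, and set $A=9R^2/\gamma$. For words of length one, let $\Phi_{\bk}=1$ and $Z_{\bk}=0$. For words of length greater than $R$, let $\Phi_{\bk}=Z_{\bk}=0$. For $|\bk|\ge3$ set
\begin{equation}\label{eq:rec}
F_{\bk}=\sigma\!\sum_{\bk=\ba\bb\bc}\!\chi(\out\ba,\out\bb,\out\bc)\Phi_{\ba}\Phi_{\bb}\Phi_{\bc}-\!\sum_{\bk=\ba\bb\bc}\!(-1)^{|\ba|}\Phi_{\ba(\out\bb)\bc}Z_{\bb}.
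\end{equation}
In the first sum $\ba,\bb,\bc$ are three words. In the second, $\bb$ is a word with $3\le|\bb|<|\bk|$, the strings $\ba,\bc$ may be empty, and $\ba(\out\bb)\bc$ is obtained by replacing $\bb$ with one letter. For $3\le|\bk|\le R$ we define recursively
$$(\Phi_{\bk},Z_{\bk})=(0,F_{\bk})\ \text{ if }|\Delta(\bk)|<\gamma,\qquad(\Phi_{\bk},Z_{\bk})=(F_{\bk}/\Delta(\bk),0)\ \text{ otherwise.}$$

\begin{proposition}\label{prop:NF}
For $q=|\bk|\ge3$ we have $|F_{\bk}|\le\gamma A^{q-2}$ and $|\Phi_{\bk}|,|Z_{\bk}|\le A^{q-2}$. The map $\Phi$ is a diffeomorphism from the ball $\|z\|<1/(10A)$ onto a set containing the ball $\|u\|\le1/(20A)$, and $\|\Phi(z)-z\|\le2A\|z\|^3$. If a solution of \eqref{eq:wick} stays in the latter ball, then $z=\Phi^{-1}(u)$ satisfies
\begin{equation}\label{eq:z}
i\dot z=\omega z+Z(z)+\mathcal E,\qquad\|\mathcal E\|\le(A\|z\|)^R.
\end{equation}
The maps $\Phi^{\pm1}$ preserve the property of being supported in a given subgroup of $\Z^2$.
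\end{proposition}

\begin{proof}
The sums in \eqref{eq:rec} vanish for $q>3R$. They contain fewer than $q^2$ terms, each bounded by $A^{q-3}$ by induction. This gives the bounds on the coefficients. Hence $\|\Phi(z)-z\|\le2A\|z\|^3$ and $\|\mathrm d\Phi(z)-\mathrm{Id}\|\le1/2$ on the first ball, and $\Phi$ is inverted by a contraction.

Now insert $u=\Phi(z)$ and $i\dot z=\omega z+Z(z)$ in \eqref{eq:wick}. The coefficient of the word $\bk$ in the difference of the two sides is $\Delta(\bk)\Phi_{\bk}+Z_{\bk}-F_{\bk}$. It vanishes for $|\bk|\le R$, and the other words contribute at most $2A^R\|z\|^{R+2}$. Applying $\mathrm d\Phi(z)^{-1}$ gives \eqref{eq:z}. The computation is legitimate in $H^s$: in the variables $e^{it\omega}u$ and $e^{it\omega}z$, the frequencies enter only through phases and the bounded coefficients $\Delta(\bk)\Phi_{\bk}$.
\end{proof}

We record two consequences. First, let $j\le3$ and $\|z\|_{\ell^1}\le1/(10A)$. The terms of $Z(z)$ having $j$ letters in prescribed sets $E_1,\dots,E_j$ have total $\ell^1$ norm
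\begin{equation}\label{eq:marked}
\lesssim\sum_qq^jA^{q-2}\|z\|_{\ell^1}^{q-j}\prod_{i\le j}\|\mathbf 1_{E_i}z\|_{\ell^1}\lesssim A\prod_{i\le j}\|\mathbf 1_{E_i}z\|_{\ell^1}.
\end{equation}
Second, the action words contribute $\theta_k(I)z_k$ to $Z(z)_k$, where $\theta_k$ is a \emph{real} polynomial in the actions $I=(|z_j|^2)_j$. An action word of length $2j+1$ with given output is determined by its even letters and by an ordering of its $j+1$ odd letters. So, when $RA^2\|I\|_{\ell^1}$ is small, $\theta_k$ is $2$-Lipschitz on $\ell^1$ and
\begin{equation}\label{eq:twist}
\theta_k(I)=-\sigma I_k+O(A^3R^2\|I\|_{\ell^1}^2).
\end{equation}

\section{Proof of Theorem \ref{th-main} \textup{ii)}}\label{sec:proof}

Fix an integer $J$ such that $(4/3)^{J(s-1)}>10K$. Let $r$ be a large integer and set
\begin{gather*}
\eta=r^{-r},\qquad\lambda=r^2\log r,\qquad M=r^3,\qquad B=r^4,\qquad D=r^6,\\
G=2^r,\qquad H=GD,\qquad N=G\lceil e^{300\lambda}\rceil,\qquad N_*=N^{C_1},\qquad R=2C_1r+1.
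\end{gather*}
The integer $C_1=C_1(s)\ge3$ is chosen so that $N_*^{1-s}\le N^{-21s}$ and $\eta^{R/5}\le N^{-20s}$ for large $r$. Implicit constants may depend on $s$, $K$ and the partition, and $o(1)$ refers to $r\to\infty$.

\subsection{A resonant configuration}
Consider the binary strings $v$ of length $|v|\le J$. Those of length $J$ are the \emph{leaves}. The others are the \emph{families}, and $\mathcal F$ denotes their set. There are distinct vectors $m_v\in\Z^2$, with non-zero first coordinates, such that for $v\in\mathcal F$
$$m_v=m_{v0}+m_{v1},\qquad m_{v0}\cdot m_{v1}=0,\qquad|m_{v0}|,|m_{v1}|\le\tfrac34|m_v|.$$
Indeed, starting from $m_\emptyset=(1,0)$, pick $m_{v0}$ among the rational points of the circle of diameter $[0,m_v]$, which are dense, and clear denominators at the end. By Pythagoras' theorem,
\begin{equation}\label{eq:gain}
\mu_s^2:=\sum_{\text{leaves}}|m_v|^{2s}\le(3/4)^{2J(s-1)}|m_\emptyset|^{2s}.
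\end{equation}
Let $Q=\prod_{v\in\mathcal F}|m_{v1}-m_{v0}|^2$.

The bath lies on the horizontal axis. We first describe it in units of $G$. A \emph{group} consists of two \emph{right} modes and two \emph{left} modes, respectively
$$D+x+y+\delta,\quad D+x'-y\qquad\text{and}\qquad-D+x+y,\quad-D+x'-y.$$
Count right modes positively and left modes negatively. The signed sum of the modes is $4D+\delta$. The signed sum of their squares is $2\delta y$ plus a term independent of $y$. To each family $v$ we attach:
\begin{itemize}
\item $r-2$ \emph{free} groups, with $\delta=0$ and $y\in\{1,\dots,M\}$;
\item two \emph{adjusting} groups, with $\delta=1$ and $\delta=B$, and $|y|\le B$;
\item one \emph{extra} left mode $-D+x_v^*$.
\end{itemize}
Since $rM=B$, the integers $x,x',x_v^*$ can be taken of size $O(B)$ in such a way that all these modes, for all families and all admissible $y$, are distinct. Let $\alpha_v\in\{1,\dots,M\}^{r-2}$ be the list of the $y$'s of the free groups. Let $P_v$ and $E_v$ be the signed sum and the signed sum of squares of the $4r+1$ modes attached to $v$. They do not depend on $\alpha_v$, and $P_v=O(rD)$, $E_v=O(r^2D^2)$. We choose $x_v^*$ so that $P_v\in Q^J\Z^2$.

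\begin{lemma}\label{lem:geom}
There are parameters $y$ for the adjusting groups, and modes $k_v=(N/G)m_v+O(rD)$ in $\Z^2$, such that for all $v\in\mathcal F$
$$k_v=k_{v0}+k_{v1}+P_v,\qquad|k_v|^2=|k_{v0}|^2+|k_{v1}|^2+E_v.$$
\end{lemma}

\begin{proof}
Given the first relation, the second one reads
\begin{equation}\label{eq:circle}
2(k_{v0}+P_v)\cdot(k_{v1}+P_v)=E_v+|P_v|^2.
\end{equation}
Let $W=\Theta rD$, where $\Theta$ is a large integer. Starting from $\xi_\emptyset=0$, we construct $k_v=(N/G+iW)m_v+\xi_v$ with $\xi_v\in Q^{J-|v|}\Z^2$ and $|\xi_v|\le CrD$, where $C$ does not depend on $\Theta$.

Given $\xi_v$, set $\xi=\xi_v+P_v$ and $m=m_{v1}-m_{v0}$. For $t\in Q^J\Z$, let
$$a(t)=-\frac{m_{v0}\cdot\xi}{|m|^2}\,m+t\,im,\qquad\xi_{v0}=a(t)-P_v,\qquad\xi_{v1}=\xi-a(t)-P_v.$$
The first relation and the divisibility condition hold. The terms in $N$ cancel in the scalar product, and we find
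$$(k_{v0}+P_v)\cdot(k_{v1}+P_v)=W\big(t|m|^2+(im_{v0})\cdot\xi\big)+a(t)\cdot(\xi-a(t)).$$
Let $t$ run from $-C'rD$ to $C'rD$. If first $C'$ and then $\Theta$ are large, this quantity crosses the value $(E_v+|P_v|^2)/2$, by steps of size $O(rD)$.

So for some $t$, equation \eqref{eq:circle} holds up to an error $O(r^7)$ when the adjusting parameters are zero. This error is even, because $E_v\equiv|P_v|^2$ modulo $2$. The adjusting groups add $2y+2By'$ to $E_v$, and this can be any even integer of size at most $2B^2=2r^8$.
\end{proof}

From now on all these modes are multiplied by $G$. The $k_v$ are called the \emph{signals}. Given $\alpha=(\alpha_v)_{v\in\mathcal F}$, the \emph{bath} is the set of the modes attached to the families, and $S$ is the set of bath modes and signals. We set
$$n_v=\sum_{\text{left modes of }v}\e_k-\sum_{\text{right modes of }v}\e_k,\qquad\ell_v=\e_{k_{v0}}+\e_{k_{v1}}-\e_{k_v}-n_v,\qquad\Lambda=\bigoplus_{v\in\mathcal F}\Z\ell_v.$$
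By Lemma \ref{lem:geom}, every $\ell\in\Lambda$ satisfies $\sum\ell_kk=0$ and $\sum\ell_k|k|^2=0$.

The cells near $\pm H$ have diameter $O(Hr^{-7})<G$. Thus \emph{each of them contains at most one point of $G\Z^2$}. The cell of $k_v$ consists of points $Nm_v+o(N)$. In particular the modes of $S$ lie in distinct cells.

\begin{lemma}\label{lem:three}
If $\ell\in\Lambda\setminus\{0\}$, then $\sum_v|\ell_{k_v}|\ge3$, with equality only if $\ell=\pm\ell_v$ for some $v$.
\end{lemma}

\begin{proof}
Write $\ell=\sum c_v\ell_v$, and consider a connected component of $\{v:c_v\ne0\}$ in the tree, with $j$ vertices. The vector $\ell$ is non-zero at its top vertex and at the $j+1$ vertices just below it. Different components give different vertices. So equality forces a single vertex, with $c_v=\pm1$.
\end{proof}

\subsection{Selection of the resonances}
For an integer sequence $n$ with finite support, let $[n]$ be the vector of its sums over the cells. Then $n\cdot\omega\in[n]\cdot X+\Z$, and $\ell_v\cdot\omega=[\ell_v]\cdot X$.

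\begin{lemma}\label{lem:select}
There is $C_2$ such that, with $\gamma=e^{-C_2r}$, almost surely for all large $r$ some $\alpha$ has the following properties.
\begin{enumerate}[i)]
\item $|\ell_v\cdot\omega|\le\eta/r$ for all $v\in\mathcal F$.
\item If $n$ is supported in $\{|k|\le N_*\}$, $\|n\|_{\ell^1}\le R+1$, $\sum_{k\notin S}|n_k|\le2$ and $|n\cdot\omega|<\gamma$, then $[n]\in[\Lambda]$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: many $\alpha$ satisfy \textup{i)}.} Let $\delta=\eta/r$. Fix $v$ and condition on all the variables except those of its free groups. Then $\ell_v\cdot\omega$ is a bounded constant plus a sum of $2(r-2)$ independent differences $X-X'$. By the local limit theorem, the event $|\ell_v\cdot\omega|\le\delta$ has probability $\pi\gtrsim\delta/\sqrt r$, the same for each $\alpha_v$.

Two choices of $\alpha_v$ that differ in every group give independent events. The other pairs form a proportion at most $r/M$ of all pairs. For two distinct choices, the joint probability is at most $2\delta\pi$. So the number of successful $\alpha_v$ has mean $M^{r-2}\pi$, and the ratio of its variance to its squared mean is at most
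$$\frac1{M^{r-2}\pi}+\frac rM\,\frac{2\delta}\pi=O(r^{-3/2}).$$
Outside an event of probability $O(r^{-3/2})$, at least $(cM^{r-2}\delta/\sqrt r)^{|\mathcal F|}$ choices of $\alpha$ therefore satisfy i).

\emph{Step 2: few of them violate \textup{ii)}.} Fix $\alpha$. We have $|S|=O(r)$ and $R=O(r)$, and only $r^{O(1)}$ cells meet $\{|k|\le N_*\}$. So there are $e^{O(r)}$ vectors $[n]$ to consider.

Let $[n]\notin[\Lambda]$ be one of them. Adding multiples of the $[\ell_v]$, with coefficients at most $R+1$ in modulus, we get a vector $n'\ne0$ that vanishes on the cells of the extra modes. If i) holds and $|n\cdot\omega|<\gamma$, then $n'\cdot X$ is within $2\gamma$ of $\Z$. This event has probability at most $4\gamma$, and it does not involve the variables of the extra modes. Conditionally on all the other variables, i) has probability at most $(2\delta)^{|\mathcal F|}$. Hence the expected number of $\alpha$ that satisfy i) and violate ii) is at most
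$$(2M^{r-2}\delta)^{|\mathcal F|}e^{O(r)}\gamma.$$
Take $C_2$ large. By Markov's inequality, this number is smaller than the one found in Step 1, outside an event of probability $e^{-r}$. The Borel--Cantelli lemma concludes the proof.
\end{proof}

The exceptional set depends only on the integers $J$ and $C_1$, so a single set of full measure serves for all $s$ and $K$. We fix $V$ in this set and $\alpha$ as in the lemma. We apply Proposition \ref{prop:NF} with these values of $\gamma$ and $R$, so that $A=e^{O(r)}$. A mode is called \emph{normal} if it belongs to $G\Z^2\setminus S$ and $|k|\le N_*$.

\begin{lemma}\label{lem:class}
Let $\bk$ be a word with output $k$ and $Z_{\bk}\ne0$.
\begin{enumerate}[i)]
\item If all its letters are in $S$, then $k\in S$ and $n(\bk)-\e_k\in\Lambda$. If they are all in the bath, $\bk$ is an action word.
\item If $k$ and one letter are normal, and the other letters are in the bath, then $\bk$ is an action word.
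\item Suppose that $k$ and one letter are normal, one letter is a signal, and the others are in the bath. Then, for some $v$, these three modes occupy the cells of $k_v,k_{v0},k_{v1}$, and the restriction of $n(\bk)$ to the bath is $\pm n_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case Lemma \ref{lem:select} gives $[n(\bk)-\e_k]=[\ell]$ with $\ell\in\Lambda$.

In case i), $k$ must lie in the cell of some $k'\in S$, and then $n(\bk)-\e_{k'}=\ell$. Since $\sum\ell_jj=0$, we get $k=k'$. If the letters are in the bath, Lemma \ref{lem:three} gives $\ell=0$.

For the other two cases, recall that no normal mode lies in a bath cell. In case ii), $[\ell]$ has norm at most $2$ outside the bath cells, so $\ell=0$. The bath letters then cancel in pairs, and the normal letter is $k$. In case iii), this norm is odd and at most $3$, so $\ell=\pm\ell_v$.
\end{proof}

\subsection{Tuning of the bath and size of its harmonics}
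Let $I^\circ$ vanish outside the bath and equal $\eta$ on the bath, except at one right mode of each family, where it equals $t_v$. Set $\Omega_k=\omega_k+\theta_k(I^\circ)$. By \eqref{eq:twist}, the equations $\ell_v\cdot\Omega=0$ read
$$t_v=2\eta+\sigma\,\ell_v\cdot\omega+O(e^{O(r)}\eta^2),\qquad v\in\mathcal F.$$
Brouwer's theorem gives a solution in the cube $|t_v-2\eta|\le2\eta/r$. We fix it and set $z^\circ=\sqrt{I^\circ}$. Thus
\begin{equation}\label{eq:tuned}
\ell\cdot\Omega=0\qquad\text{for all }\ell\in\Lambda.
\end{equation}

\begin{lemma}\label{lem:harm}
Let $f_v$ be the sum of $\Phi_{\bk}(z^\circ)^{\bk}$ over the words with letters in the bath, harmonic $n_v$ and length at most $R-2$. Then $f_v=(1+o(1))f$, where
$$f=\sqrt2\,(2r)!\,(2r+1)!\,(8H^2)^{-2r}\eta^{2r+1/2}\ge e^{-3\lambda}.$$
\end{lemma}

\begin{proof}
In this proof all letters are in the bath, so each of them is $\pm H(1+O(r^{-2}))$. Fix one of the two alternating patterns, (left, right, left, \dots) or (right, left, right, \dots). Let $h(\bk)$ be the number of letters of $\bk$ that deviate from it. A subword is compared with the induced pattern.

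In the second sum of \eqref{eq:rec}, $\bb$ is an action word by Lemma \ref{lem:class}. If its length is $2j+1$, it consists of $\out\bb$ and of $j$ pairs of equal letters in positions of opposite parity. Each pair contains exactly one deviation, so
\begin{equation}\label{eq:dev}
h(\ba(\out\bb)\bc)=h(\bk)-j.
\end{equation}

\emph{Step 1: words without deviation.} If $h(\bk)=0$ and $|\bk|=q=2j+1$, then
$$\Delta(\bk)=-(q^2-1)H^2(1+O(r^{-2})).$$
The second sum of \eqref{eq:rec} vanishes by \eqref{eq:dev}. The first has $(q^2-1)/8$ terms. All of them have $\chi=1$, because $\out\bb$ points in the direction opposite to $\out\ba$ and $\out\bc$. By induction, for $j\le2r$,
$$\Phi_{\bk}=\Big(\frac{-\sigma}{8H^2}\Big)^j(1+O(r^{-2}))^j.$$
There are $(2r)!(2r+1)!$ words of length $4r+1$ with harmonic $n_v$, and they have no deviation from the first pattern. They contribute $(1+o(1))f$.

\emph{Step 2: a bound for all words.} Let $\Gamma=(HA)^8=e^{O(r)}$. We prove by induction on $q=|\bk|$ that
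\begin{equation}\label{eq:refined}
|\Phi_{\bk}|\le H^{1-q}\,\Gamma^{h(\bk)}.
\end{equation}
If $q=1$ or $h(\bk)\ge q/8$, this follows from Proposition \ref{prop:NF}. Otherwise $|\out\bk|\ge(\frac34-o(1))qH$, while $n(\bk)\cdot\omega=(1+o(1))H^2$. Hence $|\Delta(\bk)|\ge q^2H^2/3$.

The first sum of \eqref{eq:rec} is at most $\frac18q^2H^{3-q}\Gamma^{h(\bk)}$. By \eqref{eq:dev}, each of the at most $q^2$ terms of the second is bounded by
$$H^{1-q+2j}\Gamma^{h(\bk)-j}A^{2j}\le H^{1-q}\Gamma^{h(\bk)}.$$
Dividing by $|\Delta(\bk)|$ gives \eqref{eq:refined}.

\emph{Step 3: conclusion.} A word with harmonic $n_v$ and length $4r+1+2h$ contains $h$ additional pairs, so it has $h$ deviations. Since $h\le R=O(r)$, there are at most $(2r)!(2r+1)!(Cr)^{3h}$ such words. By \eqref{eq:refined}, the words with $h\ge1$ contribute at most
$$8^{2r}f\sum_{h\ge1}(Cr^3\Gamma\eta)^h=o(f).\qedhere$$
\end{proof}

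\subsection{The coupling between high modes}
A mode is called \emph{fast} if its first coordinate has modulus at least $N^{3/4}$. The next lemma says that fast modes feel the bath only through its harmonics.

\begin{lemma}\label{lem:fast}
Let $\bk$ be a word of length $q$, with $3\le q\le R$.
\begin{enumerate}[i)]
\item If one letter is fast and the others are in the bath, then $|\Phi_{\bk}|,|Z_{\bk}|\le A^{q-2}N^{-1/2}$.
\item Suppose that two letters are fast, the others are in the bath, $|\Delta(\bk)|<\gamma$, and the first coordinate of $\out\bk$ has modulus at least $2N^{3/4}$. Then
$$Z_{\bk}=\sigma\sum\Phi_{\bx}+O(A^{q-2}N^{-1/2}).$$
The sum is over the splittings of $\bk$ into three words, two of which are the fast letters alone, and $\bx$ is the third.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a term of the first sum of \eqref{eq:rec} with $\chi\ne0$. Suppose that two of the subwords have their letters in the bath, and that the third one, $\bx$, has a fast output $j$. We claim that
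\begin{equation}\label{eq:big}
|\Delta(\bk)|+|\Delta(\bx)|\ge N^{3/4}.
\end{equation}
If $\bx$ is $\ba$ or $\bc$, then $\out\bk=j+\xi$, where $\xi$ is horizontal and of size $e^{O(r)}$. Moreover $\xi\ne0$ because $\chi\ne0$. So $\Delta(\bk)-\Delta(\bx)=-2j\cdot\xi+O(e^{O(r)})$. If $\bx=\bb$, then $\Delta(\bk)+\Delta(\bx)=-(2+o(1))|j|^2$. This proves the claim.

We prove i) by induction. In the second sum of \eqref{eq:rec}, either $\bb$ contains the fast letter, or $\bb$ is an action word of the bath. In both cases one factor is covered by the induction hypothesis. The same is true in the first sum, unless the fast letter forms a subword by itself. So $F_{\bk}=F'+F''$, where
$$|F'|\le\gamma A^{q-2}N^{-1/2}/9,\qquad|F''|\le\gamma A^{q-2}.$$
By \eqref{eq:big}, $F''=0$ unless $|\Delta(\bk)|\ge N^{3/4}$. This gives i).

For ii) we have $Z_{\bk}=F_{\bk}$. Consider the first sum. If the fast letters lie in different subwords, the term is small by i), unless both stand alone, in which case $\chi=1$. If they lie in the same subword $\bx$, then $|\Delta(\bx)|\ge N^{3/4}-1$ by \eqref{eq:big}, so $\Phi_{\bx}$ is small.

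Consider the second sum. If $\bb$ has no fast letter, it is an action word. Then $\ba(\out\bb)\bc$ has the same divisor as $\bk$, and its coefficient in $\Phi$ is zero. If $\bb$ has one fast letter, $Z_{\bb}$ is small by i). If it has two, $\out\bb$ is fast and $\Phi_{\ba(\out\bb)\bc}$ is small by i).
\end{proof}

Set $\kappa=2\sigma f$. Let $a,a',k$ be three modes occupying, in some order, the cells of $k_v,k_{v0},k_{v1}$. Consider the words with output $k$ whose letters outside the bath are $a$ and $a'$, with given parities, and whose harmonic on the bath is $\pm n_v$. They all have the same divisor. If it is smaller than $\gamma$ in modulus, and if $z=z^\circ$ on the bath, their total contribution to $Z(z)_k$ is
\begin{equation}\label{eq:coupling}
(1+o(1))\,\kappa\,z_az_{a'}\qquad\text{or}\qquad(1+o(1))\,\kappa\,z_a\overline{z_{a'}}.
\end{equation}
Indeed, the main terms of Lemma \ref{lem:fast} add up to $2\sigma f_v$, the factor $2$ coming from the exchange of $\ba$ and $\bc$. The errors add up to $O(AN^{-1/2})=o(f)$.

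\subsection{The bootstrap}
Given a small $\eps$, let $r$ be the smallest integer such that $\eta^{1/3}\le\eps$. Then $\eps\le\eta^{1/4}$ and $\lambda\sim9L^2/\log L$. Set
$$b=\frac{\eps}{2\mu_sN^s},\qquad\text{so that}\qquad N^{-2s}\le b\le e^{-300\lambda},\qquad|\kappa|\ge b^{1/100},\qquad A=b^{-o(1)}.$$

\subsubsection{The limit system}
We shall meet the dyadic model
\begin{equation}\label{eq:dyadic}
Y_j'=Y_{j-1}^2-Y_{j+1}Y_j\quad(0\le j\le J),\qquad Y_{-1}=Y_{J+1}=0,
\end{equation}
which is a truncation of the one in \cite{KP}, with equal coefficients. We start it from $Y(0)=(1,0,\dots,0)$. Since $\sum Y_j^2=1$, all the derivatives of $Y$ are bounded. Hence any component that converges has a derivative tending to $0$.

The component $Y_J$ is nondecreasing, so it converges, and therefore $Y_{J-1}\to0$. The equation for $Y_{J-1}$ then gives $Y_{J-2}\to0$, and so on. Thus $Y_J\to1$. We fix $\tau=\tau(J)$ such that $Y_J(\tau)\ge3/4$, and we set
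$$T=\frac{\tau}{|\kappa|b}\le b^{-1.02}\le\exp\Big(Cs\,\frac{L^2}{\log L}\Big).$$
Here $C$ is absolute, provided that $\eps$ is small enough.

\subsubsection{The initial datum}
Let $z(0)$ be equal to $z^\circ$ on the bath, to $i\sigma b$ at the signals of the leaves, and to $0$ elsewhere. The bath has $H^s$ norm $e^{O(r)}\sqrt\eta=o(\eps)$. So the trigonometric polynomial $u(0)=\Phi(z(0))$ has $H^s$ norm $(\frac12+o(1))\eps$.

Assume, for contradiction, that $\|u(t)\|_{H^s}<K\eps$ as long as the solution exists in $[0,T]$. It then exists on the whole interval, and it is supported in $G\Z^2$. Proposition \ref{prop:NF} applies, and $\|z\|_{H^s}=(1+o(1))\|u\|_{H^s}$. By the choice of $C_1$,
$$\|\mathcal E\|_{\ell^1}\le b^{10},\qquad\sum_{|k|>N_*}|z_k|\le b^{10}.$$
Let $w$ be the restriction of $z$ to the normal modes. We work on an interval $[0,t_1]\subset[0,T]$ on which
\begin{equation}\label{eq:boot}
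\|w\|_{\ell^1}\le b^5\qquad\text{and}\qquad|z_{k_v}|\le2b\quad\text{for all }v,
\end{equation}
and we improve both bounds. By \eqref{eq:marked}, the terms of $Z(z)$ having a letter outside $S$, or at least three signal letters, are $O(b^{2.9})$. Let $I$ denote the actions of the modes of $S$, and let $y_k=e^{i\Omega_kt}z_k$ for $k\in S$. By Lemma \ref{lem:class} i) and \eqref{eq:tuned}, every word of $Z$ with letters in $S$ and output $k$ satisfies $e^{i\Omega_kt}z^{\bk}=y^{\bk}$.

\subsubsection{The bath}
Let $k$ be in the bath. By Lemmas \ref{lem:three} and \ref{lem:class}, a word of $Z$ with output $k$ and letters in $S$ is an action word or has at least three signal letters. Hence
$$i\dot z_k=(\omega_k+\theta_k(I))z_k+O(b^{2.9}).$$
Since $\theta_k$ is real, $\|I-I^\circ\|_{\ell^1}\lesssim rb^{2.9}T+b^2$. It follows that
\begin{equation}\label{eq:freq}
\omega_k+\theta_k(I)=\Omega_k+O(b^{1.8})\qquad\text{for all }k\in S.
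\end{equation}
Integrating once more, we see that on the bath $y$ stays within $b^{0.7}$ of $z^\circ$ in $\ell^1$. This changes the coefficients in \eqref{eq:coupling} by $O(Ab^{0.7})=o(|\kappa|)$. So \eqref{eq:coupling} remains valid in the variables $y$ up to time $t_1$.

\subsubsection{The signals}
Consider a word of $Z$ with output $k_v$ and letters in $S$, at most two of which are signals. Either it is an action word, or $n(\bk)-\e_{k_v}$ is one of the vectors $\pm\ell_{v'}$. In the latter case its divisor is smaller than $\gamma$, by Lemma \ref{lem:select} i). Let $v^-$ be the father of $v$ and $\tilde v$ its sibling. From \eqref{eq:coupling} and \eqref{eq:freq} we obtain
$$i\dot y_{k_v}=\kappa\big(y_{k_{v0}}y_{k_{v1}}+y_{k_{v^-}}\overline{y_{k_{\tilde v}}}\big)+o(|\kappa|b^2).$$
The first product is absent for the leaves, and the second for the root. Without the error term, this system is solved by $i\sigma b\,Y_{J-|v|}(|\kappa|bt)$, where $Y$ is the solution of \eqref{eq:dyadic}. The rescaled time $|\kappa|bt$ stays in the fixed interval $[0,\tau]$. So Gr\"onwall's inequality gives
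\begin{equation}\label{eq:follow}
y_{k_v}(t)=i\sigma b\,\big(Y_{J-|v|}(|\kappa|bt)+o(1)\big).
\end{equation}
This improves the second bound in \eqref{eq:boot}.

\subsubsection{The normal modes}
We sort the terms of $Z(z)$ that have a normal output. By Lemma \ref{lem:class} i), none has all its letters in $S$. Those with two normal letters, or with a letter beyond $N_*$, are $O(b^9)$ by \eqref{eq:marked}. The remaining ones have exactly one normal letter, and there are three cases.
\begin{itemize}
\item With no signal letter, they are action words by Lemma \ref{lem:class} ii). They do not change $|z_k|$.
\item With one signal letter, they are described by Lemma \ref{lem:class} iii). There are $O(1)$ choices of the family, the signal and the parities. For each choice the normal letter determines the output. By \eqref{eq:coupling}, their $\ell^1$ norm is $O(|\kappa|b\|w\|_{\ell^1})$.
\item With at least two signal letters, their $\ell^1$ norm is $O(Ab^2\|w\|_{\ell^1})$, which is smaller still.
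\end{itemize}
Since $w(0)=0$, we get
$$\|w(t)\|_{\ell^1}\lesssim b^9T+|\kappa|b\int_0^t\|w(t')\|_{\ell^1}\,\mathrm dt'.$$
Hence $\|w(t)\|_{\ell^1}\le b^7$, which improves the first bound in \eqref{eq:boot}.

\subsubsection{Conclusion}
By continuity, \eqref{eq:follow} holds up to time $T$, so $|z_{k_\emptyset}(T)|\ge b/2$. With \eqref{eq:gain} this gives
$$\|u(T)\|_{H^s}\ge(1-o(1))N^s|m_\emptyset|^s\,\frac b2\ge\frac15\Big(\frac43\Big)^{J(s-1)}\eps>K\eps.$$
This contradiction proves Theorem \ref{th-main} ii). \qed

\section{Proof of the stability results}\label{sec:stab}

We return to arbitrary $d$ and $p$. This section follows the strategy of \cite{BG}. We add a gain from all the lower factors of a monomial, we allow lacunary shells, and we count the divisors more carefully.

\subsection{A stability criterion}
For a monomial $v_{k_1}\cdots v_{k_q}\overline{v_{k_{q+1}}}\cdots\overline{v_{k_{2q}}}$, write $\sum\pm$ for a sum over its indices, with the sign $-$ at the conjugated ones. It has zero momentum if $\sum\pm k_i=0$, and its divisor is $\sum\pm\omega_{k_i}$. Let $\mu_1\ge\dots\ge\mu_{2q}$ be the numbers $\max(1,|k_i|)$ in decreasing order.

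We use the following result, \cite[Theorem 2.15]{BG}. There is $C=C(d,p)$ such that, for $\nu\in(0,1)$ and $r\ge2$, a symplectic change of variables $u\mapsto v$ is defined for $\|u\|_{\ell^1}<\sqrt\nu/(Cr)$. It satisfies $\|u\|_{H^s}\lesssim_s\|v\|_{H^s}\lesssim_s\|u\|_{H^s}$ for all $s\ge0$, and it turns the Hamiltonian of \eqref{NLS} into
$$\sum_k\omega_k|v_k|^2+\sum_{q=2}^rL^{(2q)}+\mathcal R,\qquad\|\nabla\mathcal R\|_{H^s}\lesssim_sC^{2r}\Big(\frac{r^3}\nu\Big)^{r-1}\|v\|_{\ell^1}^{2r}\|v\|_{H^s}.$$
Here $L^{(2q)}$ is a real polynomial of degree $2q$. It is a sum, over ordered indices, of monomials with zero momentum and divisor smaller than $\nu$ in modulus. Its coefficients are bounded by $C^{2q}(q^2/\nu)^{q-2}$.

We divide $\Z^d$ into \emph{shells}. They are the dyadic blocks, except for Theorem \ref{th-coarse} ii), where they are the cells. A monomial is \emph{balanced} if each shell contains as many conjugated as unconjugated indices. Let $N$ be one of the radii delimiting the shells, and set
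$$\mathcal N(v)=\sum g_k|v_k|^2.$$
Here $g_k=|k|^{2s}$ for $|k|\ge N$. On a shell inside $\{|k|<N\}$, $g_k$ is its inner radius to the power $2s$, or $1$ for the first shell.

\begin{proposition}\label{prop:stab}
Let $s\ge s'>d/2$ and $a=\min(1,\frac12(s'-\frac d2))$. Let $\eps$ be small and $2\le r\le\eps^{-1/4}$. Assume that $\langle k\rangle^{2s'}\lesssim g_k$ and $\langle k\rangle^{2s}\le\Theta g_k$ for all $k$. Assume also that
\begin{itemize}
\item[\rm(H)] every unbalanced monomial with zero momentum, degree at most $2r$, $\mu_2<N$ and $\prod_{i\ge3}\mu_i<N$ has a divisor of modulus at least $\eps^{1/2}$.
\end{itemize}
If $\|u(0)\|_{H^s}\le\eps$, then the solution exists in $H^s$ and satisfies $\|u(t)\|_{H^{s'}}\lesssim\eps$ for $|t|\le\Theta^{-1}(N^{-a}+\eps^{r/2})^{-1}$.
\end{proposition}

\begin{proof}
As in \cite[\S3.3]{BG}, we may assume by approximation that $u(0)$ is smooth. Take $\nu=\eps^{1/2}$, and work on an interval where $\|u\|_{H^{s'}}\le\eps^{9/10}$. We claim that every monomial of $L^{(2q)}$ satisfies
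\begin{equation}\label{eq:comm}
\Big|\sum\pm g_{k_i}\Big|\lesssim q^{O(1)}N^{-a}\mu_1^s\mu_2^s\prod_{i\ge3}\mu_i^a.
\end{equation}
Note that $\mu_1\le2q\mu_2$, so that \eqref{eq:comm} is immediate when $\prod_{i\ge3}\mu_i\gtrsim N/q$.

If this product and $\mu_2$ are both smaller than $N$, the monomial is balanced by (H). Then all its indices lie in $\{|k|<N\}$, and the left side of \eqref{eq:comm} vanishes.

Suppose now that $\mu_2\ge N$. If the two largest indices have the same sign, the smallness of the divisor forces $\mu_3\gtrsim N/\sqrt q$, a case already treated. If they have opposite signs, then $\mu_1-\mu_2\le2q\mu_3$. The left side of \eqref{eq:comm} is then $\lesssim q\mu_1^{2s-1}\mu_3\le q\mu_1^{2s}(\mu_3/N)^a$. This proves the claim.

We have $\sum\langle k\rangle^a|v_k|\lesssim\eps^{9/10}$ and $r^3/\nu\le\eps^{-5/4}$. So \eqref{eq:comm}, Young's inequality and the bound on $\nabla\mathcal R$ give, for small $\eps$,
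$$\Big|\frac{\mathrm d}{\mathrm dt}\mathcal N(v)\Big|\le(N^{-a}+\eps^{r/2})\|v\|_{H^s}^2\le\Theta(N^{-a}+\eps^{r/2})\,\mathcal N(v).$$
Hence $\mathcal N(v)\lesssim\eps^2$ on the stated time interval. This improves the assumption on $\|u\|_{H^{s'}}$ and keeps $\|u\|_{H^s}$ bounded.
\end{proof}

\subsection{Counting the divisors}
It suffices to consider $\eps=2^{-i}$. Each cell lies in one shell, so the divisor of an unbalanced monomial belongs to $n\cdot X+\Z$ for a non-zero integer vector $n$ indexed by the cells. It is smaller than $\eps^{1/2}$ in modulus with probability $O(\eps^{1/2})$. This uses only that the $X_{\mathfrak c}$ have a bounded density and a bounded range, so the normalization of \cite{BG} is covered too.

By the Borel--Cantelli lemma, (H) holds almost surely for small $\eps$, provided that it involves at most $\eps^{-1/4}$ vectors $n$. Note that $\mu_1\le2rN$ in (H). Below, $c_0$ is a small constant.

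\begin{proof}[Proof of Theorem \ref{th-main} \textup{i)}]
Take $r=\lfloor c_0L/\log L\rfloor$ and $N=2^{\lfloor rL\rfloor}$. Only $L^{O(1)}$ cells are involved, so there are at most $L^{O(r)}\le\eps^{-1/4}$ vectors $n$. We apply Proposition \ref{prop:stab} with $s'=s$ and $\Theta=O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-coarse} \textup{i)}]
Take $r=\lfloor c_0L\rfloor$ and $N=2^{\lfloor c_0L^2\rfloor}$. There are $O(L^4)$ choices for the signs and blocks of the two largest indices. The other indices give a multiset of at most $2r$ signed block numbers $j$, whose sum is at most $c_0L^2$. Thus $\sum(1+j/L)\le3c_0L$. For any $t\ge1$, the number of such multisets is at most
$$e^{3c_0tL}\prod_{j\ge0}\big(1-e^{-t(1+j/L)}\big)^{-2}\le\exp\big(3c_0tL+Ce^{-t}L\big).$$
This is at most $\eps^{-1/8}$ if $t$ is large and then $c_0$ is small. We apply Proposition \ref{prop:stab} with $s'=s$ and $\Theta=O(1)$.
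\end{proof}

\begin{proof}[Proof of Theorem \ref{th-coarse} \textup{ii)}]
The radii $N_j=\exp\exp(j/\log j)$ satisfy $N_{j+1}\lesssim_\delta N_j^{1+\delta}$ for every $\delta>0$. Take $r=\lfloor\exp(c_0\sqrt{L/\log L})\rfloor$, and let $N$ be a radius in $[e^r,e^{2r}]$. Only $O(\log r\log\log r)$ shells are involved. So the number of vectors $n$ is at most
$$(4r+1)^{O(\log r\log\log r)}\le\exp(Cc_0^2L)\le\eps^{-1/4}.$$
Taking $\delta$ small, we have $\langle k\rangle^{2s'}\lesssim g_k$, and we may choose $\Theta=N^{a/2}$. Since $\eps^{r/2}\le N^{-a}$, Proposition \ref{prop:stab} gives a time at least $\frac12e^{ar/2}$. This proves the statement for any $c<c_0$.
\end{proof}

\end{document}
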